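\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\Av}{\mathbb{E}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}

\title{Hurwitz spaces of general type for $PSL_2(q)$\\ and other simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every prime power $q>1000$, all components of the reduced Hurwitz spaces of $PSL_2(q)$-covers of the projective line are of general type, once the number of branch points is large enough. The branch points are unordered, and the ramification type is arbitrary. We obtain the same conclusion for all simple groups of Lie type over large fields, provided that the inertia groups have prime power order coprime to $6$. In particular, none of these spaces is unirational. The proof compares the canonical degree of a one-parameter family of covers with the Chern numbers of vector bundles attached to logarithms of the inertia generators.
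\end{abstract}

\section{Introduction}

A finite group with trivial centre is the Galois group of a regular extension of $\QQ(t)$ exactly when one of its Hurwitz spaces has a rational point (\cite{FV}; see \cite{D} for a recent survey). In practice such points come from rational parametrizations, mostly of spaces of small dimension, cf.\ \cite{MM}. On the other hand, the general theorems which provide components defined over $\QQ$ need many branch points. This raises the question of the birational type of Hurwitz spaces when the group is fixed and the number of branch points grows. Can they stay unirational, or do they become of general type, as the moduli spaces of curves do?

Previous work on this question has concentrated on simply branched covers of degree $d$. Their Hurwitz spaces are unirational in every genus if $d\le 5$ (\cite{AC}), and in various further cases (\cite{Ge}, \cite{ST}). If $d$ is large compared with the genus, the Kodaira dimension can be studied through moduli of pointed curves (\cite{Mu}). Farkas and Mullane (\cite{FM}) showed that the Hurwitz stack has big canonical class if the branch points are \emph{ordered}. In inverse Galois theory the branch points are usually not rational, so the unordered spaces are the relevant ones. The case $d\le5$ shows that these can behave quite differently.

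Here we answer the question for the groups $PSL_2(q)$ with $q>1000$: every component with sufficiently many branch points is of general type, whatever its ramification type. We also answer it for many ramification types in other simple groups. Table \ref{overview} lists the cases covered. We know of no earlier non-abelian simple group for which the question was settled for all ramification types.

\begin{table}[h]
\centering
\begin{tabular}{llp{72mm}}
Result & $G$ & Inertia generators\\ \hline
Theorem \ref{simple} & simple, class sizes $\ge1000$ & prime power order coprime to $6$; each non-trivial power commutes with at most $1/1000$ of its conjugates\\
Corollary \ref{lie} & Lie type over $\mathbb{F}_q$, $q>2000$ & prime power order coprime to $6$\\
Theorem \ref{psl} & $PSL_2(q)$, $q>1000$ & arbitrary
\end{tabular}
\caption{Hurwitz spaces shown to be of general type for $r\ge r_0(G)$ branch points}
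\label{overview}
\end{table}

The difficulty lies in the collisions of two branch points with equal monodromy. There the Hurwitz space is unramified over the space of binary forms, and such collisions lower the canonical degree of a family. We show that in a family through a general cover they are outweighed by the other degenerations. The margin is small, and it vanishes for the obvious choice of vector bundles when the degenerate cover has a component of Euclidean type $(2,3,6)$, $(2,4,4)$ or $(3,3,3)$. We obtain a positive margin by averaging over a suitable family of bundles.

Section \ref{background} collects the background. Sections \ref{families} and \ref{local} reduce the problem to two conditions on the group, which are verified in Sections \ref{sec_lie} and \ref{sec_psl}. All varieties are complex, except in Section \ref{concl}.

\section{Theoretical background}\label{background}

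\subsection{Hurwitz spaces}

Throughout, $G$ is a non-abelian finite simple group. The inner Hurwitz space $\mathcal{H}^{in}_r(G)$ parametrizes connected Galois covers of $\PP^1$ with $r$ unordered branch points, together with an identification of the deck group with $G$. It is a finite \'etale cover of the space of $r$-element subsets of $\PP^1$, and its components correspond to braid orbits (\cite{FV}). The conjugacy classes of the canonical inertia generators are constant on a component. We call them its \emph{inertia classes}. The \emph{reduced} Hurwitz space is
\[\mathcal{H}^{red}_r(G):=\mathcal{H}^{in}_r(G)/PGL_2(\CC).\]
It has dimension $r-3$ and is finite over $M_{0,r}/S_r$. A component is said to be of general type if its smooth projective models are.

We always assume $r\ge100$. A general set of $r$ points has no automorphisms, and $Z(G)=1$. Hence a dense open subset of each component carries a universal family, consisting of a smooth conic bundle and a $G$-cover of it.

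\subsection{Plane curve singularities}

Let $P$ be a singular point of a reduced curve $B$ on a smooth surface. Blow up points, as few as possible, until the strict transform is smooth and the total transform has normal crossings. (Thus a node is blown up once.) We write $Q\ge P$ for the points blown up, and $m_Q$ for the multiplicity of the strict transform at $Q$. A point on two exceptional curves is called a \emph{satellite}. All other points, including $P$, are \emph{free}.

The first order equisingular deformations of the germ form an ideal $I^{es}_P$ which contains a local equation of $B$ and its partial derivatives (\cite{Wa}). Its colength is
\[\tau_P=\sum_{Q\ge P}\frac{m_Q(m_Q+1)}2-\#\{Q\ge P\text{ free}\}-1,\]
see \cite[Chapter II.2]{GLS}. We rewrite this as
\begin{equation}\label{tau}
2\tau_P=\sum_{Q\ge P}m_Q^2+\sigma_P-2,\qquad
\sigma_P:=\sum_{Q\text{ free}}(m_Q-2)+\sum_{Q\text{ satellite}}m_Q .
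\end{equation}
Put $M_P:=\sum_{Q\ge P}m_Q$. A \emph{chain} is a maximal sequence of consecutive free points of multiplicity $2$. Let $l_P$ be the number of points which belong to a chain but are not its first point.

\begin{lemma}\label{comb}
\begin{itemize}
\item[a)] $\sigma_P\ge\sum_{m_Q\ge3}(m_Q-2)$. If the tangent cone at $P$ contains a line with multiplicity at least $3$, then $\sigma_P\ge m_P-1$.
\item[b)] $M_P\le 21\sigma_P+2l_P+4$.
\end{itemize}
\end{lemma}

\begin{proof}
A free point of multiplicity $1$ is blown up only if the curve is tangent there to the exceptional curve. The next point is then a satellite of multiplicity $1$, and the terms of this pair in $\sigma_P$ cancel. Call the remaining satellites, and the free points of multiplicity at least $3$, \emph{heavy}. Then $\sigma_P$ is the sum of the terms of the heavy points, and these are positive. This gives the first claim.

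Suppose that the strict transform meets the first exceptional curve at $Q$ with multiplicity at least $3$. If $m_Q\ge3$, then $Q$ is heavy. If $m_Q=2$, it is followed by a heavy satellite. If $m_Q=1$, it is followed by two satellites, and the second one is heavy. This proves a).

The multiplicities of the heavy points add up to at most $3\sigma_P$. A chain starts at $P$ or directly after a heavy point, so there are at most $1+3\sigma_P$ chains. A cancelling pair follows a heavy point or the end of a chain, so there are at most $1+6\sigma_P$ pairs. Adding up gives b).
\end{proof}

\subsection{A criterion for general type}

\begin{lemma}\label{crit}
Let $H$ be a smooth projective variety of dimension $n$, let $\mathcal{A}$ be a big, base point free divisor on $H$, and let $\epsilon>0$ be rational. Suppose that
\[K_X\cdot C\ge\epsilon\,\mathcal{A}\cdot C\]
for every normal projective variety $X$ birational to $H$, and every curve $C$ cut out by general members of a very ample linear system on $X$. (The right side is computed on $H$.) Then $H$ is of general type.
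\end{lemma}

\begin{proof}
Let $t_0$ be the infimum of all $t$ for which $K_H+t\mathcal{A}$ is big. We must show $t_0<0$, so assume $t_0\ge0$. For rational $t>t_0$, choose $\Delta\sim_\QQ t\mathcal{A}$ with $(H,\Delta)$ klt. By \cite{BCHM} this pair has a log canonical model $X$. The divisor $L=K_X+\Delta_X$ is ample, and on a common resolution $K_H+\Delta-L$ is effective. The hypothesis gives $L^n\ge(\epsilon+t)\,\mathcal{A}\cdot L^{n-1}$.

By Siu's inequality \cite[Theorem 2.2.15]{La}, a difference $L-L'$ of nef classes is big if $L^n>nL'\cdot L^{n-1}$. So $L-\frac\epsilon n\mathcal{A}$ is big, and hence so is $K_H+(t-\frac\epsilon n)\mathcal{A}$. For $t$ close to $t_0$ this is a contradiction.
\end{proof}

\section{One-parameter families of covers}\label{families}

\subsection{The canonical degree}

Let $X$ be a normal projective model of a component of $\mathcal{H}^{red}_r(G)$. Let $\mathcal{C}\to T$ be the family of general complete intersection curves for a very ample system. These curves lie in the smooth locus, and $\mathcal{C}\to X$ is smooth.

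Over the geometric generic point of $T$, the universal conic acquires a section by Tsen's theorem. It therefore extends to a $\PP^1$-bundle over the curve. The $r$ branch points sweep out a curve $B_{hor}$, and $B_{hor}^2\ge0$ because its discriminant has degree $\frac{r-1}rB_{hor}^2$. An elementary transformation at a point of multiplicity $m$ changes $B_{hor}^2$ by $r(r-2m)$. We choose the bundle with $B_{hor}^2$ minimal, so that all multiplicities of $B_{hor}$ are at most $r/2$. The full branch curve of the $G$-cover consists of $B_{hor}$ and possibly some fibres.

After an \'etale base change on $T$, these data spread out to a $\PP^1$-bundle $p:\mathcal{S}\to\mathcal{C}$ whose branch curves form an equisingular family over $T$. Take a general point of $T$, and denote the fibres over it by
\[p:S\to C,\qquad B=\bigcup_jB_j\subset S.\]
Each irreducible component $B_j$ has an inertia class $c_j$. Let $\tS\to S$ resolve the singular points of $B$ as in Section \ref{background}. The strict transform $\tB$ is the disjoint union of the smooth curves $\tB_j$. Put $M:=\sum_PM_P$. All multiplicities satisfy $m_Q\le r/2+1$.

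\begin{prop}\label{canon}
$\displaystyle 2K_X\cdot C\ \ge\ \sum_P(\sigma_P-2)-\tB^2-\frac{B^2}r$.
\end{prop}

\begin{proof}
The bundle $\mathcal{T}=(p_*T_{\mathcal S})|_C$ is an extension of $T_{\mathcal C}|_C$ by the bundle $p_*T_{S/C}$, which has degree $0$. Let $\mathcal{N}\subset\OO_B(B)$ be the subsheaf defined by the ideals $I^{es}_P$. Apply vector fields to a local equation of the branch divisor. Derivatives along $S$ lie in the Jacobian ideal, and derivatives along $T$ are equisingular deformations. So we obtain a map $\mathcal{T}\to p_*\mathcal{N}$.

At the generic point of $C$ this map is injective on $p_*T_{S/C}$, and modulo this subbundle it is the differential of $\mathcal{C}\to M_{0,r}/S_r$. It therefore has rank $r$, and the saturation of its kernel embeds into $T_{\mathcal{C}/X}|_C$ with torsion cokernel. Hence
\[-K_X\cdot C=\deg\mathcal{T}-\deg T_{\mathcal{C}/X}|_C\le\deg p_*\mathcal{N}.\]

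If $F\subset B$ is a fibre, a vector field transversal to $F$ gives a section of $\mathcal{N}$ near $F$ which is non-zero on $F$. Since $R^1p_*\OO_B=0$, it follows that $R^1p_*\mathcal{N}=0$. Numerically $B\equiv-\frac r2K_{S/C}+\frac{B^2}{2r}F$, so Riemann--Roch gives
\[\deg p_*\mathcal{N}=\tfrac12\left(1+\tfrac1r\right)B^2-\sum_P\tau_P .\]
Now use \eqref{tau} and $\tB^2=B^2-\sum m_Q^2$.
\end{proof}

It remains to bound $\tB^2$ from above. We do this in two ways and add the results.

\subsection{An inequality from the Hodge index theorem}

For a singular point $P$, let $\Lambda_P\le G$ be the monodromy group of the cover near $P$. For a branch $\beta$ at $P$, let $a_\beta\in\Lambda_P$ be the image of a meridian, and let $m_{\beta,Q}$ be the multiplicity of $\beta$ at $Q$. We denote by $\Theta_Q$ the total transform of the exceptional curve over $Q$. These classes are pairwise orthogonal, and $\Theta_Q^2=-1$.

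\begin{lemma}\label{hodge}
Let $U$ be a real orthogonal representation of $G$, and let $u_j:c_j\to U$ be equivariant maps with $\sum_{a\in c_j}u_j(a)=0$. For a branch $\beta$ of $B_j$ at $P$, let $\bar u_\beta$ be the average of $u_j(a_\beta)$ under $\Lambda_P$. Then
\[\sum_j|u_j|^2\,\tB_j^2+\sum_Pw'_P\le0,\qquad\text{where }\ w'_P:=\sum_{Q\ge P}\Big|\sum_\beta m_{\beta,Q}\,\bar u_\beta\Big|^2 .\]
\end{lemma}

\begin{proof}
Let $f:Y_0\to\tS$ be the normalized $G$-cover. It has only quotient singularities. The components $R$ of $f^{-1}(\tB)$ are pairwise disjoint, and each has a canonical inertia generator $a_R$. Form a divisor $D$ with coefficients in $U$ as follows. Take $f^*\tB_j$, and multiply each component $R$ by $u_j(a_R)$. On the connected component of the fibre over $P$ with stabilizer $\Lambda_P$, add $\sum_{\beta,Q}m_{\beta,Q}f^*\Theta_Q\otimes\bar u_\beta$, and extend equivariantly.

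Then $D$ has degree $0$ on the fibres of $Y_0\to C$, so $D^2\le0$ by the Hodge index theorem. The strict transform of $\beta$ meets $\Theta_Q$ with multiplicity $m_{\beta,Q}$. Therefore $D^2/|G|=\sum_j|u_j|^2\tB_j^2+2\sum_Pw'_P-\sum_Pw'_P$.
\end{proof}

Taking only one $u_j$ non-zero gives $\tB_j^2\le0$. The Riemann--Hurwitz formula for the horizontal components, together with $K_{S/C}\cdot B_{hor}\le0$, gives $\tB^2\ge-M$. Thus
\begin{equation}\label{rough}
\sum_j|\tB_j^2|\le M,\qquad 0\le B^2\le\sum_Qm_Q^2\le rM .
\end{equation}

\subsection{An inequality from vector bundles}

For each non-trivial class $c$, fix $a\in c$ and a subgroup $A$ of the centre of $C_G(a)$ with $a\in A$. For $b=gag^{-1}$ and $x\in\CC[A]$, the element $x_b:=gxg^{-1}$ depends only on $b$. If $b$ and $b'$ commute, then so do all such elements attached to $b$ and to $b'$.

\begin{defi}[Logarithm]
A logarithm for $c$ is a self-adjoint element $\alpha\in\CC[A]$ with $\exp(2\pi i\alpha)=a$.
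\end{defi}

We will use a fixed finite set of logarithms, depending only on $G$. Constants implied by $O(\cdot)$ depend only on $G$.

Let $\rho:G\to GL(V)$ be irreducible, of dimension $n$, and choose a logarithm $\alpha_j$ for each component $B_j$. Let $W$ be the $n$-dimensional $\CC(S)$-vector space of $G$-equivariant $V$-valued rational functions on $Y_0$. Let $E$ be the following reflexive, hence locally free, sheaf on $S$ with generic fibre $W$. Outside $B$ it consists of the regular functions. At a smooth point of $B$ on $B_j$, with local equation $x$ and local monodromy $b$, it is generated by the functions $x^{\rho((\alpha_j)_b)}v$, $v\in V$. The same recipe defines a bundle on $\PP^1$ for a single cover with a logarithm at each branch point.

The next lemma is a special case of a theorem of Landesman and Litt \cite[Theorem 1.3.4]{LL}; see also \cite{BHH}. In genus zero the proof is short.

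\begin{lemma}\label{gap}
For a dense open set of covers (in the complex topology), the bundle on $\PP^1$ is $\bigoplus\OO(e_i)$ with $0\le e_i-e_{i+1}\le1$.
\end{lemma}

\begin{proof}
Let the branch points $x_1,\dots,x_r\in\CC$ vary in a small open set on which the splitting type is constant. The bundle $E$ on the total space has a flat logarithmic connection $\nabla$ with irreducible monodromy. A gap of size at least $2$ gives a subbundle $E'$ such that $\mathrm{Hom}(E',(E/E')(1))=0$ on every fibre.

The vector fields $\partial_x+\sum\partial_{x_i}$ and $(x-x_i)\partial_{x_i}$ are tangent to the branch divisor and have at most a simple pole at $x=\infty$. So the maps $E'\to(E/E')(1)$ which they induce via $\nabla$ vanish. They span the tangent space at a general point. Hence $E'$ is horizontal, a contradiction.
\end{proof}

We may assume that $C$ passes through a cover as in Lemma \ref{gap}, for all $\rho$ and all choices of logarithms. By semicontinuity, $E$ restricts to $\bigoplus\OO(e_i)$ on the generic fibre of $S$, with $e_1\ge\dots\ge e_n\ge e_1-n$. Choose $\xi_i\in W$ spanning the $i$-th summand.

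By Kawamata's covering lemma \cite[Proposition 4.1.12]{La} there is a smooth projective surface $Y$, generically finite over $Y_0$, on which the pullback of $\tB$ is divisible by the exponent of $G$. We suppress pullbacks from the notation, and divide intersection numbers on $Y$ by $\deg(Y/S)$. Define a bundle $\EE$ on $Y$ as follows. Away from $\tB$ it is $V\otimes\OO_Y$. Near the preimage of a curve $R$ over $\tB_j$ it is $\bigoplus_tV_t\otimes\OO_Y(-t\tB)$, where $V_t$ is the $t$-eigenspace of $\rho((\alpha_j)_{a_R})$. Outside the fibres over the singular points of $B$, it is the pullback of $E$.

After blowing up $Y$, the flag defined by $\xi_1,\dots,\xi_n$ gives a filtration of $\EE$ by subbundles. Let $D_i$ be the divisor of $\xi_i$ as a rational section of the $i$-th quotient. We may take $\CC(Y)/\CC(S)$ Galois and $Y$ equivariant. Then the $D_i$ are invariant, so we may regard them as $\QQ$-divisors on a blow-up of $\tS$. Write
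\[D_i=L_i+Z_i,\qquad Z_i=\sum_Qz_{i,Q}\Theta_Q,\]
where $L_i$ is an integral divisor on $S$, of degree $e_i$ on the fibres. Here $Q$ runs through all the points blown up, including the new ones. Since $\det\rho=1$, we have $\det\EE=\OO(-\sum_j\tr\rho(\alpha_j)\tB_j)$, and so
\begin{equation}\label{trace}
\sum_iZ_i=\sum_j\tr\rho(\alpha_j)\,(B_j-\tB_j).
\end{equation}

For a tuple $x=(x_1,\dots,x_n)$ of numbers or of divisors, with mean $\bar x$, put
\[\var(x):=\frac{12}n\sum_i(x_i-\bar x)^2 .\]
For a self-adjoint operator, $\var$ refers to its eigenvalues. The factor $12$ makes $\var$ equal to $1$ for the uniform distribution on a unit interval. For $P\in S$, let
\[w_P:=\sum_{Q\text{ over }P}\var(z_{1,Q},\dots,z_{n,Q})\ge0 .\]
Now $\frac n{12}\var(D)=2\,\mathrm{ch}_2(\EE)-\frac1nc_1(\EE)^2$. Computing this from the definition of $\EE$, we get
\begin{equation}\label{identity}
\sum_j\var(\rho(\alpha_j))\,\tB_j^2=\var(D)=\var(L)-\sum_Pw_P .
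\end{equation}

The following is an approximate Bogomolov inequality. Such inequalities were applied to families of curves by Moriwaki (\cite{Mo}), and underlie the Maroni and syzygy divisors on spaces of simply branched covers (\cite{St}, \cite{DP}). In isomonodromy the corresponding divisor is that of Malgrange (\cite{Ma}).

\begin{prop}\label{bog}
$\displaystyle\sum_j\var(\rho(\alpha_j))\,\tB_j^2+\sum_Pw_P\le O(M/\sqrt r)$.
\end{prop}

\begin{proof}
By \eqref{identity} we have to bound $\var(L)$ from above. Write $L_i-\bar L\equiv-\frac12(e_i-\bar e)K_{S/C}+b_iF$. Then
\[\var(L)=\frac{24}n\sum_{i<n}(e_i-e_{i+1})(b_1+\dots+b_i).\]
On each curve $\Gamma\subset Y$ lying over $\tB_j$, the bundle $\EE$ is a sum of line bundles of degree $O(|\tB_j\cdot\Gamma|)$. This bounds the degrees of its subbundles from above. Summing over $\Gamma$ and $j$ and using \eqref{rough}, we find
\[\sum_{l\le i}(D_l-\bar D)\cdot\tB\le O(M).\]

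Insert $\tB=B-\sum m_Q\Theta_Q$, and put $w=\sum_Pw_P$. The divisors $L_l$ contribute at least $r(b_1+\dots+b_i)$ to the left side, because the $e_l$ decrease and $B^2\ge0$. By Cauchy--Schwarz and \eqref{rough}, the $Z_l$ contribute $O(\sqrt{wrM})$. Hence
\[\var(L)\le O\big(M/r+\sqrt{wM/r}\big).\]
By \eqref{identity} we also have $w\le\var(L)+O(M)$. Together these give $w=O(M)$, and the claim follows.
\end{proof}

\subsection{Averaging over logarithms}\label{average}

Put $\delta:=1/1000$ and $h:=51/50$.

\begin{defi}[Sparse element]
An element $x\in G$ is sparse if it commutes with at most $\delta|x^G|$ elements of its conjugacy class $x^G$.
\end{defi}

From now on we make the following assumptions.
\begin{itemize}
\item[(S1)] Every non-trivial class of $G$ has at least $1/\delta$ elements.
\item[(S2)] For each inertia class of the component, all elements of $A\setminus\{1\}$ are sparse.
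\item[(S3)] For each class, either $A=\langle a\rangle$, or $a$ has order $3$, $4$ or $6$.
\end{itemize}
Note that (S2) applies to the horizontal components of $B$, and that at most one branch through any point is vertical.

Define $\omega:\RR/\ZZ\to\RR$ by $\omega(x)=12x(1-x)$ for $0\le x\le1$. A tuple of integers with mean $\bar x$ has $\var\ge\omega(\bar x)$.

We now define a random logarithm for each class. Let $e$ be the order of $a$, and let $\alpha^0$ be the logarithm with eigenvalues $0,\frac1e,\dots,\frac{e-1}e$.
\begin{itemize}
\item[1)] If $A=\langle a\rangle$, take $\alpha^0$. Otherwise fix a subset of the characters of $A/\langle a\rangle$ whose proportion $\varphi$ lies in $[\frac13,\frac12]$, and let $\Pi\in\CC[A]$ be the corresponding idempotent. Define $\kappa$ by $\kappa\,\omega(\varphi)=1+\frac{e^2}{108}$. Then $\kappa\le\frac12$. Take $\alpha^0+\Pi$ with probability $\kappa$, and $\alpha^0$ otherwise.
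\item[2)] Let $\sum_{x\in A}y_xx$ be the result of 1). Choose a character $\chi$ of $A$ uniformly, write $\chi(a)=\exp(2\pi it)$ with $0\le t<1$, and put $\alpha:=\sum_xy_x\chi(x)x-t$. This is again a logarithm.
\end{itemize}
We make these choices independently for the different components $B_j$. We also choose $\rho$ at random, with probability $(\dim\rho)^2/|G|$. The expectation is denoted by $\Av$. Averaging a distribution of eigenvalues over $\rho$ gives the distribution in the regular representation.

Let $\mu(\alpha)$ be the mean eigenvalue of $\alpha$ in the regular representation, and $\mu_\rho(\alpha)$ the one in $\rho$. Put
\[\lambda_x:=12\,\Av|y_x|^2,\qquad h_c:=\sum_{x\ne1}\lambda_x,\qquad\epsilon_c:=\sum_{x\ne1}\frac{\lambda_x}{|x^G|}.\]
In the regular representation, $\var(\alpha^0)=1-e^{-2}$ and $\var(\alpha^0+\Pi)=1-e^{-2}+e^{-2}\omega(\varphi)$. So $h_c=1-e^{-2}$ if $A=\langle a\rangle$, and $h_c=\frac{109}{108}$ otherwise. By (S1), $\epsilon_c<0.00101$.

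Let $\mathrm{cov}$ be the bilinear form belonging to $\var$, and write $[\,\cdot\,]$ for the indicator of a statement. Orthogonality of the characters of $A$ and of $G$ gives, for commuting $b,b'\in c$,
\begin{equation}\label{cov}
12\,\Av\big(\mu_\rho(\alpha)-\mu(\alpha)\big)^2=\epsilon_c,\qquad
\Av\,\mathrm{cov}\big(\rho(\alpha_b),\rho(\alpha_{b'})\big)=\sum_{x\ne1}\lambda_x[x_b=x_{b'}]-\epsilon_c .
\end{equation}
In particular $\Av\var(\rho(\alpha))=h_c-\epsilon_c$. For logarithms of different components the expected covariance is $0$.

We will use \eqref{cov} in the following form. Suppose that for each $\rho$ we are given an $n$-tuple of numbers with mean $\sum_jk_j\mu_\rho(\alpha_j)$, where $k_j\ge0$ and $k=\sum k_j$. Let $\var_{reg}$ belong to the mixture of these tuples over all $\rho$. It exceeds the average of the individual variances by the variance of the means. So
\begin{equation}\label{mix}
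\Av\var\ \ge\ \Av\var_{reg}-0.00101\,k^2 .
\end{equation}

\begin{lemma}\label{omega}
\begin{itemize}
\item[a)] The mean of $\omega$ on a coset of a non-trivial finite subgroup of $\RR/\ZZ$ is at least $\frac32$.
\item[b)] If $A\ne\langle a\rangle$, then $\Av\,\omega(e\mu(\alpha)+x)\ge1+\frac{e^2}{108}$ for all $x\in\RR$.
\end{itemize}
\end{lemma}

\begin{proof}
The mean on $x+\frac1m\ZZ$ is $2-\frac2{m^2}+\frac{\omega(mx)}{m^2}$, which gives a). In b), the expectation has the form $(1-\kappa)\omega(y)+\kappa\,\omega(y+\varphi)$. As a function of $y\in\RR/\ZZ$ this is concave on both arcs between $0$ and $-\varphi$. So it is at least $\kappa\,\omega(\varphi)$.
\end{proof}

Next we choose the vectors for Lemma \ref{hodge}. They serve to give all components the same weight $h$, and to cancel the term $-\epsilon_c$ in \eqref{cov}.

\begin{lemma}\label{vectors}
There are an orthogonal representation $U$ and an equivariant map $u:G\setminus\{1\}\to U$ with the following properties.
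\begin{itemize}
\item[a)] The linear relations among the $u(b)$ are generated by the relations $\sum_{b\in c}u(b)=0$.
\item[b)] $|u(b)|^2=h-h_c+\epsilon_c$ for $b\in c$.
\item[c)] Let $b$ lie in an inertia class $c$ of the component, and let $b'\neq1$ commute with $b$. Then $u(b)\cdot u(b')>0$. If $b'\in c$, then $u(b)\cdot u(b')>\epsilon_c$.
\item[d)] The mean $\bar u$ of $u$ on the involutions of a subgroup $S_3$ satisfies $|\bar u|^2>\frac1{12}$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct the Gram matrix. On a class $x^G$ in which each element commutes with exactly $N$ elements, put
\[K(y,y')=[y=y']+\frac{[yy'=y'y]}N-\frac2{|x^G|}.\]
The commuting matrix has row sums $N$ and diagonal entries $1$, so its eigenvalues exceed $-N$. Thus $K$ has row sums zero and is positive definite on the functions of sum zero. Its diagonal entries lie in $[1-2\delta,2]$. If $x$ is sparse and $y,y'$ commute, then $2\delta K(y,y')\ge1/|x^G|$.

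For $b,b'\in c$, prescribe
\[u(b)\cdot u(b')=t_cK(b,b')+2\delta\sum_{x\ne1}\lambda_xK(x_b,x_{b'}).\]
For $b=b'$ the second term is less than $0.005$, whereas $h-h_c>0.01$. So b) holds for a suitable $t_c>0$. For $b\in c$ and $b'\in c'\ne c$, prescribe $u(b)\cdot u(b')=\iota\,([bb'=b'b]-\pi_{c,c'})$, where $\pi_{c,c'}$ is the proportion of commuting pairs in $c\times c'$. As $G$ is simple, $\pi_{c,c'}<1$. For small $\iota>0$ the whole matrix is positive definite on the functions with sum zero on every class. This gives a) and c).

On a class of involutions the Gram matrix is a multiple of $K$, and $|u(b)|^2\ge h-\frac34=0.27$. For non-commuting $b,b'$ we have $u(b)\cdot u(b')\ge-3\delta|u(b)|^2$. So $|\bar u|^2\ge0.09\,(1-6\delta)$, which gives d).
\end{proof}

Apply Lemma \ref{hodge} with $u_j=u|_{c_j}$, and add the expectation of Proposition \ref{bog}. With $\gamma_P:=\Av w_P+w'_P$ we obtain
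\begin{equation}\label{main}
h\,\tB^2+\sum_P\gamma_P\le O(M/\sqrt r),
\end{equation}
where $P$ now runs through the singular points of $B$ only.

\section{Contributions of the degenerate covers}\label{local}

In view of Proposition \ref{canon} and \eqref{main}, we need $\gamma_P>(2-\sigma_P)h$. This means $\gamma_P>2.04$ at double points, and at most $\gamma_P>1.02$ at triple points. For a branch $\beta$ of $B_j$, we write $\alpha_\beta:=(\alpha_j)_{a_\beta}$.

\subsection{Weighted homogeneous singularities}

Let $P$ be a double point $y^2=x^\ell$ or an ordinary triple point. In suitable analytic coordinates, $B$ is weighted homogeneous for coprime weights $(p_1,p_2)$. These are $(2,\ell)$ for odd $\ell$, $(1,\ell/2)$ for even $\ell$, and $(1,1)$ for the triple point. Let $f_\beta$ be the equations of the branches, $k_\beta$ their weighted degrees, and $k=\sum k_\beta$.

The germ of $E$ extends to $\CC^2$ and is equivariant for a finite cover of $\CC^*$. It therefore has a basis of weighted homogeneous sections $g_i$, of degrees $d_i\in\QQ$. Their determinant is a constant times $\prod f_\beta^{\tr\rho(\alpha_\beta)}$, so the mean of the $d_i$ is $\sum_\beta k_\beta\,\mu_\rho(\alpha_\beta)$.

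\begin{lemma}\label{qh}
$w_P\ge\var(d)/(p_1p_2)$.
\end{lemma}

\begin{proof}
The surface $\tS$ dominates the weighted blow-up at $P$, whose exceptional divisor $\Theta$ has $\Theta^2=-1/(p_1p_2)$. An orbifold chart of this blow-up is obtained by moving a slice with the weighted action of a parameter $t$. In such a chart, $\Theta$ is given by $t=0$, and both $\tB$ and the sections $t^{-d_i}g_i$ are independent of $t$. Hence $\EE=\bigoplus\OO(d_i\Theta)\,g_i$ near the fibre over $P$.

Let $\EE'$ be equal to $\bigoplus\OO\,g_i$ near this fibre, and to $\EE$ elsewhere. Form $D'_i$ and $w^{\mathrm{new}}_P\ge0$ from $\EE'$ and the same flag. Comparing Chern characters gives $\var(D')-\var(D)=\var(d)/(p_1p_2)$. On the other hand, $D_i$ and $D_i'$ differ only over $P$, so this difference equals $w_P-w^{\mathrm{new}}_P$.
\end{proof}

\begin{lemma}\label{abelian}
If $P$ is as above and $\Lambda_P$ is abelian, then $\gamma_P\ge2h+\eta_0$, where $\eta_0>0$ depends only on $G$.
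\end{lemma}

\begin{proof}
The $\alpha_\beta$ commute, and $E$ is generated by the sections $\prod f_\beta^{\rho(\alpha_\beta)}v$. So the $d_i$ are the eigenvalues of $\sum k_\beta\,\rho(\alpha_\beta)$. Moreover $w'_P=|\sum k_\beta u(a_\beta)|^2/(p_1p_2)$. Expand both squares and use \eqref{cov} and Lemma \ref{vectors}. The diagonal terms add up to $h\sum k_\beta^2/(p_1p_2)$. This is $2h$ for a node, and at least $3h$ in the other cases. Each mixed term is positive, and bounded below in terms of $G$.
\end{proof}

Now let $P$ be a cusp ($\ell=3$, $k=6$), a tacnode ($\ell=4$, $k=4$) or an ordinary triple point ($k=3$), and let $\Lambda_P$ be non-abelian. We call such points \emph{critical}.

Let $z\in\Lambda_P$ be the monodromy along a general circle orbit. It is central. In terms of meridians, $z$ is $(ab)^3$ with $aba=bab$, or $(ab)^2$, or $abc$, respectively. The group $\Lambda_P/\langle z\rangle$ is the monodromy group of a cover of the weighted projective line with three special points, namely the branches of $B$ and the orbifold points. It is not cyclic. Hence none of the three corresponding elements lies in $\langle z\rangle$.

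Decompose the regular representation into the eigenspaces $V_\theta$ on which $z$ acts as $\exp(2\pi i\theta)$. Correspondingly, collect the degrees $d_i\in\theta+\ZZ$, and let $\bar d_\theta$ be their mean. It equals $\sum_\beta k_\beta\tr(\alpha_\beta|V_\theta)/\dim V_\theta$. Let $\Omega_P$ be the average over $\theta$ of
\[\omega\Big(\bar d_\theta-\theta+\frac{k+1}2\Big).\]

\begin{lemma}\label{critical}
At a critical point, $\var_{reg}(d)\ge p_1^2+p_2^2-2+\Omega_P$.
\end{lemma}

\begin{proof}
It suffices to bound the variance on each $V_\theta$. The numbers $d_i-\theta$ are integers, which settles the triple point.

Let $p\in\{2,3\}$ be one of the weights, and evaluate the $g_i$ at a point of $\CC^2\setminus B$ with stabilizer of order $p$. This gives an eigenbasis, with eigenvalues $\exp(2\pi id_i/p)$, for an element $g\in\Lambda_P$ with $g^p=z$. As $g\notin\langle z\rangle$, the elements $g,\dots,g^{p-1}$ have trace zero on $V_\theta$. So the integers $d_i-\theta$ are equidistributed modulo $p$.

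Subtract from them the integer nearest to their mean, and let $t\in[-\frac12,\frac12]$ be the new mean. Every integer $m$ satisfies
\[m^2\ge[2\nmid m]\qquad\text{and}\qquad m^2\ge4\,[3\nmid m]-3\,[2\nmid m].\]
So the mean square is at least $\frac12$ for a tacnode and at least $\frac76$ for a cusp. Thus $\var\ge6-12t^2$, respectively $\var\ge14-12t^2$. Finally $\omega(t+\frac12)=3-12t^2$.
\end{proof}

This leads to our first condition.
\begin{itemize}
\item[(A)] At every critical point, either $\Av\,\Omega_P\ge1+\frac{k^2}{108}$, or $P$ is a cusp with $\Lambda_P\cong S_3$.
\end{itemize}
If the inequality holds, then Lemmas \ref{qh} and \ref{critical} and \eqref{mix} give
\begin{equation}\label{numbers}
\gamma_P\ge\begin{cases}
\frac{37}{18}-0.007>2.048&\text{for a cusp,}\\[2pt]
\frac{56}{27}-0.009>2.06&\text{for a tacnode,}\\[2pt]
\frac{13}{12}-0.010>1.07&\text{for a triple point.}
\end{cases}
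\end{equation}
For a cusp with group $S_3$ we have $w'_P=6|\bar u|^2>\frac12$ by Lemma \ref{vectors}d). So $\gamma_P>\frac{11}6-0.007+\frac12$, and \eqref{numbers} holds as well.

The next lemma will verify (A) in most cases.

\begin{lemma}\label{shift}
Let $B_j$ pass through a critical point $P$, and let $k_j$ be the sum of the $k_\beta$ over its branches. Let $a$ and $A$ belong to $c_j$. Let $A_P\le A$ be generated by those $x$ for which $x_{a_\beta}\in\langle z\rangle$ for some branch $\beta$ of $B_j$. If $a^{k_j}\notin A_P$, then $\Av\,\Omega_P\ge\frac32$.
\end{lemma}

\begin{proof}
Elements outside $\langle z\rangle$ have trace zero on $V_\theta$. Multiply the character $\chi$ in the definition of $\alpha_j$ by a character $\chi'$ of $A/A_P$. This multiplies $\exp(2\pi i\bar d_\theta)$ by $\chi'(a)^{-k_j}$. Now apply Lemma \ref{omega}a).
\end{proof}

\subsection{The remaining singularities}

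For the other singularities a cruder estimate is enough. It needs our second condition.
\begin{itemize}
\item[(B)] Let $k_j\ge0$ be integers with sum $k\in\{2,3,4\}$, and let $k_j>0$ for some horizontal $B_j$. Then $\Av\,\omega\big(\sum k_j\mu(\alpha_j)\big)\ge1$, unless $k=4$ and all $c_j$ with $k_j>0$ consist of involutions.
\end{itemize}

\begin{lemma}\label{tails}
Assume (B).
\begin{itemize}
\item[a)] Let $m_P\in\{3,4\}$. Then the term $Q=P$ contributes at least $0.73$ to $\Av w_P$. A possible exception occurs only if $m_P=4$, all $a_\beta$ are involutions, and the first exceptional curve has trivial inertia.
\item[b)] Let $Q=P$ be a double point, or let $Q>P$ be a free point at which the strict transform meets the exceptional curve with multiplicity $2$. Choose coordinates at $Q$ in which the strict transform is $y^2=x^\ell$, $\ell\ge1$, and the exceptional curve (if any) is $x=0$. Then $Q$ and the points over it contribute at least $0.73\,\ell/2$ to $\Av w_P$.
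\item[c)] If $P$ is a double point with $\ell=5$ and $\Lambda_P$ is non-abelian, then $\Av w_P\ge2.2$.
\end{itemize}
\end{lemma}

\begin{proof}
We first make a general observation. Let $g\in G$ have order $m$. Suppose that for each $\rho$ we have real numbers $t_1,\dots,t_n$ such that the $\exp(2\pi it_i)$ are the eigenvalues of $\rho(g)$, and with mean $\sum k_j\mu_\rho(\alpha_j)$, where the $k_j$ are as in (B). Their mixture over $\rho$ is equidistributed on $\frac1m\ZZ/\ZZ$, so $\var_{reg}\ge1-m^{-2}$. If $m=1$, it is integral, so $\var_{reg}\ge\omega(\sum k_j\mu(\alpha_j))$. By \eqref{mix} we get $\Av\var(t)\ge0.73$, unless $m=1$ and we are in the exceptional case of (B). If $m\ge3$ and $k=2$, we get $\Av\var(t)\ge0.88$.

Let $\nu$ be a divisorial or monomial valuation whose centre on $\tS$ is not contained in $\tB$. Extend it to $\CC(Y)$, and to vectors by taking the minimum over the coordinates. Then
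\[\nu(D_i)=\nu(\xi_1\wedge\dots\wedge\xi_i)-\nu(\xi_1\wedge\dots\wedge\xi_{i-1}).\]
After completion, $W$ has an orthogonal basis consisting of fractional monomials times eigenvectors of the inertia group. Modulo the value group of $\CC(S)$, the values on the successive quotients of a flag do not depend on the flag, up to order. So the $\nu(D_i)$ are congruent to the values of these monomials.

a) Let $\nu$ be the order along the first exceptional curve. Then $z_{i,P}\equiv\nu(D_i)$ modulo $\ZZ$. The mean of the $z_{i,P}$ is given by \eqref{trace}. So the observation applies to $t_i=z_{i,P}$, with $k=m_P$ and $g$ the inertia generator of this curve.

b) Let $\nu_s$ be the monomial valuation with $\nu_s(x)=1$ and $\nu_s(y)=s$. Put
\[c_i(s)=\sum_{Q'\ge Q}z_{i,Q'}\,\nu_s(\Theta_{Q'}).\]
If $Q'$ is not a torus fixed point of a toric blow-up, then $\nu_s(\Theta_{Q'})=0$. Otherwise $Q'$ corresponds to a Farey interval $[a/b,\,c/d]\subset[0,\infty]$. Then $\nu_s(\Theta_{Q'})$ equals $\min(bs-a,\,c-ds)$ on this interval and vanishes outside it. The derivatives of these functions are orthonormal in $L^2(0,\infty)$. Hence
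\[\sum_{Q'\ge Q}\var(z_{1,Q'},\dots,z_{n,Q'})\ \ge\ \int_0^{\ell/2}\var\big(c_1'(s),\dots,c_n'(s)\big)\,ds .\]

Let $s<\ell/2$ be irrational. The centre of $\nu_s$ is not on $\tB$, and its value group is $\ZZ+\ZZ s$. The function $\nu_s(D_i)$ is piecewise linear with rational coefficients. So its slopes are, modulo $\ZZ$, the exponents of $y$ in the monomials above. These belong to the monodromy $g$ of a loop in the $y$-direction around both roots of $y^2=x^\ell$. The difference $\nu_s(D_i)-c_i(s)$ is the value of a divisor at $Q$ whose coefficients are integral except along $x=0$, so it has integral slope. By \eqref{trace}, the mean of the $c_i'(s)$ is $\sum k_j\mu_\rho(\alpha_j)$, where $k_j$ is the number of roots lying on $B_j$. At least one root lies on a horizontal component. So the observation applies to $t_i=c_i'(s)$, with $k=2$.

c) Here $g=ab$, and $(ab)^5$ is central. If $g$ had order at most $2$, it would be central, and $\Lambda_P=\langle a,g\rangle$ would be abelian. So the integrand in b) has expectation at least $0.88$.
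\end{proof}

\subsection{Summation}

\begin{prop}\label{general}
Let $G$ and the groups $A$ be fixed. There is $r_0$ such that the following holds for all $r\ge r_0$. If a component of $\mathcal{H}^{red}_r(G)$ satisfies (S1)--(S3), and all its families from Section \ref{families} satisfy (A) and (B), then it is of general type.
\end{prop}

\begin{proof}
We claim that there is $\eta>0$, depending only on $G$, such that at every singular point
\begin{equation}\label{claim}
\sigma_P-2+\frac{\gamma_P}h-\sum_{Q\ge P,\ m_Q>100}\frac{m_Q^2}r\ \ge\ \eta M_P .
\end{equation}
Lemma \ref{tails}b) applies at the first point of each chain of length $m\ge2$, with $\ell\ge2m$. The sets of points involved are disjoint for different chains. Thus $\gamma_P\ge0.7\,l_P$.

Suppose that $\sigma_P\ge3$. Since $m_Q/r\le0.51$, Lemma \ref{comb}a) shows that the sum in \eqref{claim} is at most $0.53\,\sigma_P$. It is empty unless $\sigma_P\ge99$. So the left side is at least $\sigma_P/3+l_P/2$, and \eqref{claim} follows from Lemma \ref{comb}b).

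Suppose that $\sigma_P\le2$. Then $m_P\le4$ and $M_P\le2l_P+46$. As $\gamma_P\ge0.7\,l_P$, it is enough to bound $\gamma_P-(2-\sigma_P)h$ from below by a positive constant. There are three cases.
\begin{itemize}
\item $m_P=2$. If $\Lambda_P$ is abelian, use Lemma \ref{abelian}. Otherwise $\ell\ge3$. Use \eqref{numbers} for $\ell=3,4$, Lemma \ref{tails}c) for $\ell=5$, and Lemma \ref{tails}b) for $\ell\ge6$. In each case $\gamma_P>2.048$.
\item $m_P=3$, so that $\sigma_P\ge1$. For three distinct tangents, use Lemma \ref{abelian} or \eqref{numbers}. For two distinct tangents, parts a) and b) of Lemma \ref{tails} give $\gamma_P\ge0.73+0.365>1.09$. For a triple tangent, $\sigma_P=2$, and part a) suffices.
\item $m_P=4$, so that $\sigma_P=2$ and no tangent has multiplicity above $2$. If there is a double tangent, use Lemma \ref{tails}b). Otherwise use Lemma \ref{tails}a). In its exceptional case, $\Lambda_P$ is generated by four involutions with product $1$. It is then solvable, and so contains no non-trivial class of $G$. By Lemma \ref{vectors}a), $w'_P=|\sum\bar u_\beta|^2>0$. Only finitely many values can occur.
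\end{itemize}
This proves \eqref{claim}.

The points with $m_Q\le100$ contribute at most $100M/r$ to $\sum m_Q^2/r$. So Proposition \ref{canon}, \eqref{rough}, \eqref{main} and \eqref{claim} give
\[2K_X\cdot C\ \ge\ \big(\eta-O(r^{-1/2})\big)M\ \ge\ \frac\eta2M\ \ge\ \frac\eta{2r}B^2\]
for $r\ge r_0$.

Choose $N$ such that the $SL_2$-invariants of degree $N$ of binary forms of degree $r$ embed $M_{0,r}/S_r$ into projective space. On a suitable smooth projective model of our component, they define a big, base point free divisor $\mathcal{A}$. On $C$ they give sections of a line bundle of degree $NB_{hor}^2/(2r)$. Hence $\mathcal{A}\cdot C\le NB^2/(2r)$, and $K_X\cdot C\ge\frac\eta{2N}\,\mathcal{A}\cdot C$. The constant does not depend on $X$ or $C$, so Lemma \ref{crit} applies.
\end{proof}

\section{Inertia groups of prime power order}\label{sec_lie}

\begin{thm}\label{simple}
Let $G$ be a non-abelian finite simple group whose non-trivial classes all have at least $1000$ elements. There is $r_0(G)$ with the following property. Let $r\ge r_0(G)$, and let $\mathcal{H}$ be a component of $\mathcal{H}^{red}_r(G)$. Suppose that every element of an inertia class of $\mathcal{H}$ has prime power order coprime to $6$, and that its non-trivial powers are sparse. Then $\mathcal{H}$ is of general type.
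\end{thm}

\begin{proof}
Take $A=\langle a\rangle$ for all classes. Then (S1)--(S3) hold.

Let $B_j$ be a horizontal component through a critical point $P$. No $a_\beta$ lies in $\langle z\rangle$, and $A$ has a unique maximal subgroup, so $A_P\ne A$. Since $k_j\in\{1,2,3,4,6\}$, the element $a^{k_j}$ generates $A$. Thus (A) follows from Lemma \ref{shift}.

In (B), some horizontal component has $a^{k_j}\ne1$. For it, $k_j\mu(\alpha_j)$ is equidistributed on a coset of a non-trivial subgroup of $\RR/\ZZ$. So (B) follows from Lemma \ref{omega}a), and Proposition \ref{general} applies.
\end{proof}

\begin{cor}\label{lie}
Let $G$ be a simple group of Lie type over $\mathbb{F}_q$, of any rank, with $q>2000$. For $r\ge r_0(G)$, every component of $\mathcal{H}^{red}_r(G)$ whose inertia groups have prime power orders coprime to $6$ is of general type.
\end{cor}

\begin{proof}
Suppose that $G$ is not of type $PSL_2$. By a theorem of Liebeck and Saxl (\cite[Theorem 1]{LS}), a non-trivial element fixes a proportion of at most $4/(3q)$ of the points in any non-trivial transitive action of $G$. (Their other exceptions have $q\le3$.) Applied to the action on a conjugacy class, this shows that all non-trivial elements are sparse. For $PSL_2$ this is checked directly in the next section. The class of a sparse element has at least $1000$ elements, so Theorem \ref{simple} applies.
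\end{proof}

\section{Arbitrary ramification types for $PSL_2(q)$}\label{sec_psl}

\subsection{Group theoretic data}

Let $G=PSL_2(q)$ with $q>1000$, so that $q\ge1009$. We use the following classical facts (\cite[Chapter II.8]{Hu}). If $q$ is odd, the centralizer of an involution is dihedral of order $q\pm1$. All other centralizers of non-trivial elements are abelian, of order at least $(q-1)/2$.

A unipotent element commutes with a proportion $1/(q+1)$ of its conjugates. A semisimple element of order greater than $2$ commutes with only two of them. For an involution in odd characteristic, the proportion is at most $(q+3)/(q(q-1))$. So every non-trivial element is sparse.

We take $A=C_G(a)$ if $a$ has order $3$, $4$ or $6$, and $A=\langle a\rangle$ otherwise. Then (S1)--(S3) hold, and Lemma \ref{omega}b) is available for the orders $3$, $4$ and $6$. For an involution, $\mu(\alpha)\equiv\frac14$ modulo $\frac12\ZZ$.

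\subsection{Verification of the conditions}

\begin{thm}\label{psl}
For every prime power $q>1000$ there is $r_0(q)$ such that, for all $r\ge r_0(q)$, every component of $\mathcal{H}^{red}_r(PSL_2(q))$ is of general type.
\end{thm}

\begin{proof}
By Proposition \ref{general} it suffices to check (A) and (B).

\emph{Condition (B).} If $a^{k_j}\ne1$ for some component, use Lemma \ref{omega}a). Otherwise each order divides the corresponding $k_j$. Apart from the excluded case, there is then only one component, and its order is $k$. For $k=3,4$ use Lemma \ref{omega}b). For $k=2$ we have $\omega(2\mu(\alpha))=\omega(\frac12)=3$.

\emph{Condition (A) for $z=1$.} Here $A_P=1$ and $\theta=0$. By Lemma \ref{shift} we may assume $a^{k_j}=1$ for every component through $P$. A tacnode with two involutions would have abelian $\Lambda_P$, since $(ab)^2=1$. So there is only one component through $P$. If $e$ is the order of its inertia group, then $(k,e)$ is one of
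\[(3,3),\quad(4,4),\quad(6,6),\quad(6,3),\quad(6,2).\]
In the first three cases $\bar d_0=e\mu(\alpha)$, and (A) is Lemma \ref{omega}b). In the fourth case, step 1) of Section \ref{average} selects $\alpha^0$ with probability at least $\frac12$. Then $\bar d_0=6\mu(\alpha)$ is an integer and $\Omega_P=3$. So $\Av\,\Omega_P\ge\frac32$. In the last case $\Lambda_P\cong S_3$.

\emph{Condition (A) for $z\ne1$.} As $\Lambda_P$ is non-abelian, $q$ is odd, $z$ is an involution, and $\Lambda_P$ lies in the dihedral group $C_G(z)$.

At a cusp, the two meridians are conjugate in $\Lambda_P$, so both are reflections. Then $aba=bab$ gives $z=(ab)^3=1$, so this case does not occur.

At a tacnode, $ab$ has order $4$, so again both meridians are reflections. They have trace zero on both spaces $V_\theta$, and so $\bar d_\theta\in\ZZ$. The values $\theta=0$ and $\theta=\frac12$ contribute $3$ and $0$, whence $\Omega_P=\frac32$.

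At a triple point, the product of the meridians is the rotation $z$. So two of them are reflections, and the third is a rotation outside $\langle z\rangle$. The latter has order greater than $2$, so it is the only branch of its component. For this component $k_j=1$ and $a\notin A_P$, and Lemma \ref{shift} applies.
\end{proof}

\noindent{\bf Remark:}\\
The cases $(k,e)=(3,3)$, $(4,4)$ and $(6,6)$ are the three Euclidean triangle groups. With the logarithms $\alpha^0$ and their translates alone, $\Omega_P$ would vanish identically in these cases. This is the reason for introducing the idempotent $\Pi$, which requires the centre of $C_G(a)$ to be larger than $\langle a\rangle$.

\section{Concluding remarks and applications}\label{concl}

A variety of general type is not covered by rational or elliptic curves. According to the Bombieri--Lang conjecture, its points over a number field are not Zariski dense. This gives the following consequences.

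\begin{cor}
Let $\mathcal{H}$ be a component of $\mathcal{H}^{in}_r(G)$ whose reduced space is as in Theorem \ref{simple} or Theorem \ref{psl}.
\begin{itemize}
\item[a)] $\mathcal{H}$ is not unirational, even over $\CC$. A very general cover in $\mathcal{H}$ belongs to no non-isotrivial family of $G$-covers over a rational or elliptic curve.
\item[b)] If the Bombieri--Lang conjecture holds, then the $G$-covers defined over a given number field are not Zariski dense in $\mathcal{H}$.
\end{itemize}
\end{cor}

In particular, for each $q>1000$ only finitely many components of all the spaces $\mathcal{H}^{in}_r(PSL_2(q))$ together are unirational. A regular realization of such a group over $\QQ$ therefore cannot be found by adding many branch points and parametrizing a whole component.

This does not exclude rational points on proper subvarieties. For instance, the pullbacks of a fixed cover along all rational functions of a given degree form a unirational subvariety, and these covers have arbitrarily many branch points. They do not satisfy the conclusion of Lemma \ref{gap}.

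We have not tried to optimize the constant $1000$ or to make $r_0(G)$ explicit. Our results also leave open the general ramification types for simple groups other than $PSL_2(q)$, as well as classes which are not sparse, such as the $3$-cycles in alternating groups.

\end{document}
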